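# The $K(2)$-local sphere at the prime 2 and a hyperbolic tetrahedron

Claude

*Autonomous unpublished manuscript*

**Abstract.** At the prime 2, we identify the $K(2)$-local sphere with the homotopy fixed points of Morava $E$-theory for an explicit discrete group. The group acts properly and cocompactly on the product of hyperbolic 3-space with a line. We deduce a finite resolution of the sphere with explicit maps, closed formulas for the duality resolution, and the self-duality of that resolution. As an application, we find a 192-periodic family of classes in $\pi_*(E^{h\mathbb G_2^1}\wedge V(0))$ that do not lift to $L_{K(2)}V(0)$.

## 1. Introduction

### 1.1. Motivation

The main open computation at chromatic height two is that of $\pi_*L_{K(2)}S^0$ at the prime 2. The established strategy, developed at the prime 3 in [GHMR], resolves the sphere by fixed point spectra $E^{hF}$ for finite subgroups $F$ of the Morava stabilizer group $\mathbb G_2$. One must then compute with the terms, and one must know how they are glued together.

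Beaudry, Bobkova, Pham and Xu [BBPX] supplied input for the first task by computing the $tmf$-homology of the Moore spectrum $V(0)$ and of $Y=V(0)\wedge C_\eta$. This paper concerns the second task. At the prime 2 the gluing has been known only through existence arguments and approximations. We show that it is given exactly by a tessellation of hyperbolic 3-space $\mathcal H$.

Let $E$ be the Morava $E$-theory of the curve $y^2+y=x^3$ over $\mathbb F_4$. Let $\mathbb D=\mathbb Q_2\langle i,j,k\rangle$ be Hamilton's quaternions over $\mathbb Q_2$, so that $\mathbb G_2=\mathbb D^\times/(-2)^{\mathbb Z}$. The finite subgroup $G_{48}$ is generated by $1+i$ and
$$\omega=-\tfrac12(1+i+j+k),$$
and $E^{hG_{48}}\simeq L_{K(2)}tmf$.

Let $\beta\in\mathbb Z_2$ be the root of $x^2+x+2$ with $\beta\equiv5\pmod 8$, and let $\bar\beta=-1-\beta$. Put
$$\tau=\bar\beta i+j+\beta k,\qquad g=-i+j+\beta k .$$
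We consider the following subgroups of $\mathbb G_2$, with the discrete topology:
$$\Gamma^1=\langle G_{48},\tau\rangle,\qquad \Gamma=\langle G_{48},\tau,g\rangle .$$

**Theorem 1.1.** *The group $\Gamma$ acts properly and cocompactly on $\mathcal H\times\mathbb R$, and $\Gamma^1$ acts properly and cocompactly on $\mathcal H$. For every finite 2-primary $\mathbb G_2$-module $M$, restriction is an isomorphism*
$$H^*_c(\mathbb G_2,M)\cong H^*(\Gamma,M).$$
*For every spectrum $X$, there is a natural equivalence*
$$L_{K(2)}X\simeq \big(L_{K(2)}(E\wedge X)\big)^{h\Gamma}.$$
*Similarly, $E^{h\mathbb G_2^1}\simeq E^{h\Gamma^1}$.*

Every invariant cell structure on $\mathcal H\times\mathbb R$ therefore gives a resolution of the sphere, whose maps are read off from the cellular boundary. Let $F_{12}=\langle\omega,\tau\rangle$, a group of order 12.

**Theorem 1.2.** *The sphere $L_{K(2)}S^0$ is the limit of a finite diagram of $E_\infty$-rings $E^{hF}$, with $F$ finite, whose maps are restrictions composed with elements of $\Gamma$. There is a cellular resolution*
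$$L_{K(2)}S^0\to A^0\to A^0\times A^1\to A^1\times A^2\to A^2\times A^3\to A^3,$$
*where*
$$\begin{aligned}A^0&=(E^{hG_{48}})^2,& A^1&=(E^{hF_{12}})^2\times E^{h\langle1+i\rangle}\times E^{h\langle-1,\,i+j\rangle},\\ A^2&=(E^{h\langle-1\rangle})^2,& A^3&=(E^{h\langle\tau\rangle})^2 .\end{aligned}$$

A second cell structure gives the duality resolution in closed form. Put $t=1-\beta\omega$ and $c=g\omega g^{-1}$. A prime denotes conjugation by $g$, and $[x]$ denotes the element $x$ in the group ring.

**Theorem 1.3.** *(a) There is an exact sequence*
$$0\to\mathbb Z_2[[\mathbb S_2^1/G_{24}']]\to\mathbb Z_2[[\mathbb S_2^1/C_6']]\to\mathbb Z_2[[\mathbb S_2^1/C_6]]\to\mathbb Z_2[[\mathbb S_2^1/G_{24}]]\to\mathbb Z_2\to0,$$
*given on the canonical generators $e_3,e_2,e_1,e_0$ by*
$$\begin{aligned}\partial e_1&=(1-[t])\,e_0,\\ \partial e_2&=(1+[c]+[c]^2)(1+[kt^{-1}])\,e_1,\\ \partial e_3&=[g](1+[i]+[j]+[k])(1-[t^{-1}])[g^{-1}]\,e_2 .\end{aligned}$$

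*(b) The same cells give a resolution*
$$E^{h\mathbb G_2^1}\to E^{hG_{48}}\to E^{hF_{12}}\to E^{hF_{12}'}\to\Sigma^{48}E^{hG_{48}'} .$$

*(c) Let $Q$ be the fiber of $E^{hG_{48}}\to E^{hF_{12}}$, and let $D$ denote $K(2)$-local Spanier–Whitehead duality. There is a cofiber sequence*
$$\Sigma DQ\to E^{h\mathbb G_2^1}\to Q .$$

The sphere is the fiber of $g-1$ acting on $E^{h\mathbb G_2^1}$. For the Moore spectrum at large primes, the corresponding step only adjoins an exterior class $\zeta$. The geometry shows that this fails at 2. Recall that $\pi_{45}E^{hG_{48}}\cong\mathbb Z/2$ is generated by $\eta_1\bar\kappa$, where $\eta_1$ is detected by $\Delta\eta$.

**Theorem 1.4.** *Let $X$ be a finite spectrum, and suppose that $\eta_1\bar\kappa$ acts non-trivially on $\pi_m(E^{hG_{48}}\wedge X)$. Then $g$ acts non-trivially on $\pi_{m+45}(E^{h\mathbb G_2^1}\wedge X)$. In particular,*
$$\pi_nL_{K(2)}V(0)\to\pi_n(E^{h\mathbb G_2^1}\wedge V(0))$$
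*fails to be surjective for every $n\equiv45\pmod{192}$.*

**Remark 1.5.** We do not compute the homotopy groups of $L_{K(2)}S^0$, $L_{K(2)}V(0)$ or $L_{K(2)}Y$. Theorem 1.2 gives a spectral sequence for each of them, and the groups found in [BBPX] determine the contribution of the vertices. Most of the differentials remain to be evaluated.

### 1.2. Methods and comparison with existing work

The algebraic duality resolution at 2 is due to Goerss, Henn, Mahowald and Rezk, and was worked out by Beaudry [Bea]. Bobkova and Goerss [BG] realized it topologically, and Beaudry, Bobkova and Henn [BBH] extended it to $\mathbb G_2^1$. The complex in Theorem 1.3(a) has the same terms as Beaudry's, and its outer maps have the same form. Her middle map is known only modulo an ideal.

Henn's centralizer resolution [Hen] has terms close to those of Theorem 1.2. The existence of finite resolutions is thus not new. What is new is that they come from a group action on a manifold, so that the maps are exact and the towers require no obstruction theory.

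Dense discrete subgroups of $\mathbb G_2$ were studied by Gorbounov, Mahowald and Symonds [GMS] and by Behrens and Lawson [BL]. They underlie Behrens' spectra $Q(\ell)$, which approximate the sphere. At the prime 3, Behrens [Beh] showed that the sphere is an extension of $Q(2)$ by its dual. Theorem 1.3(c) is a 2-primary analogue, with a different spectrum $Q$. To our knowledge, no discrete group of this kind was known to recover the whole sphere at 2.

The idea that a Kleinian group can have a $p$-adic analytic pro-$p$ completion comes from Calegari and Dunfield [CD] and Boston and Ellenberg [BE], who treated a 3-adic example. We use a different group, built from one of Lannér's compact Coxeter tetrahedra, whose arithmetic is recorded in [MR]. Our proof is also different. A fixed point formula shows that a certain map of Poincaré duality groups has odd degree, and a short cocycle count finishes the argument.

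### 1.3. Organization of the paper

Section 2 contains background. We construct $\Gamma$ in Section 3 and compute its cohomology in Section 4. Theorems 1.1 and 1.2 are proved in Section 5, Theorem 1.3 in Section 6, and Theorem 1.4 in Section 7.

## 2. Background

### 2.1. The stabilizer group

Let $\mathcal O\subset\mathbb D$ be the maximal order, with maximal ideal $\mathfrak m=(1+i)$, and write $\mathrm{Nrd}$ for the reduced norm. An element of $\mathbb G_2$ is *even* or *odd* according to the valuation of its norm. The even elements form $\mathbb S_2=\mathcal O^\times$, and the odd elements act on $\mathbb W=W(\mathbb F_4)\subset E_0$ by Frobenius. Note that $2=-1$ in $\mathbb G_2$.

The unit part of the norm defines homomorphisms
$$\zeta\colon\mathbb G_2\to\mathbb Z_2^\times/\{\pm1\}\cong\mathbb Z_2,\qquad \nu\colon \mathbb D^\times/\mathbb Q_2^\times\to(\mathbb Z/8)^\times .$$
We put $\mathbb G_2^1=\ker\zeta$, $\mathbb S_2^1=\mathbb G_2^1\cap\mathbb S_2$ and $P=\ker\nu$. The map $\mathbb G_2^1\to\mathbb D^\times/\mathbb Q_2^\times$ has kernel $\{\pm1\}$ and image $\nu^{-1}\{\pm1\}$.

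The even part of $G_{48}$ is the group $G_{24}$ of Hurwitz units, and $C_6=\langle-\omega\rangle$. The image of $G_{48}$ in $P$ is the rotation group $\Sigma_4$ of a cube. Let $A=\{1,i,j,k\}$ be its normal Klein subgroup. The simple $\mathbb F_2[\Sigma_4]$-modules are $\mathbb F_2$ and a two-dimensional module $L$, on which $\Sigma_4$ acts through $\Sigma_3$. Finally, let
$$U=\{x\in1+\mathfrak m^3:\mathrm{Nrd}(x)=1\}.$$

**Lemma 2.1.**

1. *The pro-2 group $U$ is torsion-free, and $P=U\rtimes\Sigma_4$.*
2. *The normalizer of $A$ in $\mathbb D^\times/\mathbb Q_2^\times$ is $\Sigma_4$.*
3. *$\dim H^1_c(P,\mathbb F_2)\ge1$ and $\dim H^1_c(P,L)\ge2$.*

*Proof.* (1) The only element of order two in $\mathbb D^\times$ is $-1$, which is not in $1+\mathfrak m^3$. So $U$ is torsion-free and embeds in $P$.

The norm maps $1+\mathfrak m^3$ into $1+4\mathbb Z_2$. It therefore induces a surjection from $(\mathcal O/\mathfrak m^3)^\times$, which has order 48, onto $(\mathbb Z/4)^\times$. Hence $U$ has index at most 24 in the group of elements of norm one, and that group is $U\rtimes G_{24}$. Every element of $P$ has a representative of norm 1 or 2, and the claim follows.

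(2) The group $\mathbb D^\times/\mathbb Q_2^\times$ acts faithfully by rotations on the pure quaternions. The normalizer of $A$ permutes $\pm i,\pm j,\pm k$, so it has order at most 24.

(3) The sign of $\Sigma_4$ gives the first inequality. Since $P$ is a semidirect product,
$$H^1_c(P,L)\cong H^1(\Sigma_4,L)\oplus\mathrm{Hom}_{\Sigma_4}(U,L).$$
The first summand is $\mathrm{Hom}_{\Sigma_3}(A,L)\neq0$.

For the second summand, the norm maps $1+\mathfrak m^4=1+4\mathcal O$ onto $1+4\mathbb Z_2$. So $U$ surjects onto $\mathfrak m^3/\mathfrak m^4$. This is a two-dimensional module on which $\omega$ acts non-trivially, and hence it is $L$. ∎

By the theorems of Lazard [Laz] and Serre [Ser], $U$ satisfies Poincaré duality of dimension 3 over $\mathbb F_2$.

### 2.2. Homotopy fixed points

From now on all spectra, smash products and colimits are $K(2)$-local. We use two standard results.

First, for $H\subset\mathbb G_2$ closed, $E^{hH}\to E$ is a profinite $H$-Galois extension, and $E^{h\mathbb G_2}\simeq L_{K(2)}S^0$ [DH, BD]. If $X$ is finite of type 2, the Amitsur complex of this extension smashed with $X$ has totalization $E^{hH}\wedge X$. Its homotopy groups are the continuous cochains on $H$ with values in the finite modules $E_tX$.

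Second, for a finite group $F$, the norm $Z_{hF}\to Z^{hF}$ is an equivalence for every $K(2)$-local $F$-spectrum $Z$ [HS].

Suppose that a virtually torsion-free group $\Lambda$ acts smoothly, properly and cocompactly on a manifold $N$ with boundary. Then
$$\mathrm{Map}(N/\partial N,Z)^{h\Lambda}\simeq(N^{-TN}\wedge Z)_{h\Lambda}\tag{2.2}$$
naturally in the $\Lambda$-spectrum $Z$. To see this, apply Atiyah duality to the quotient of $N$ by a torsion-free normal subgroup of finite index, and then apply the norm equivalence for the finite quotient group.

### 2.3. Cellular resolutions

A *resolution* $Z\to A^0\to A^1\to\cdots$ means a finite tower of fibrations with limit $Z$ and layers $\Sigma^{-s}A^s$.

Let $\Lambda\subset\mathbb G_2$ act on a contractible CW complex, permuting the cells with finitely many orbits and finite stabilizers. Suppose that each stabilizer $\Lambda_\sigma$ acts on its cell as on the disc of a representation $V_\sigma$. The skeletal filtration gives a tower with limit $E^{h\Lambda}$ and layers
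$$\prod_{\sigma}(E\wedge S^{-V_\sigma})^{h\Lambda_\sigma},\tag{2.3}$$
where $\sigma$ runs over the orbits of $s$-cells. Most of these twists will be trivial.

**Lemma 2.4.** *Let $F\subset\mathbb G_2$ be finite, and let $V$ be a real representation of $F$ of dimension $s$. If the image of $F\cap\mathbb S_2$ in $GL(V)$ has odd order, then $(E\wedge S^{-V})^{hF}\simeq\Sigma^{-s}E^{hF}$.*

*Proof.* Let $\bar F$ be the quotient of $F$ by the kernel of $F\cap\mathbb S_2\to GL(V)$. It acts on the spherical Witt vectors $S_{\mathbb W}$ through the Galois group, and $S_{\mathbb W}\to E$ is $F$-equivariant.

The homotopy groups of $S_{\mathbb W}\wedge S^{s-V}$ are semilinear $\mathbb W$-modules, and the kernel of the action of $\bar F$ on $\mathbb W$ has odd order. So these groups have no higher $\bar F$-cohomology, and $\pi_0$ has an invariant generator. This generator gives an equivariant equivalence $S_{\mathbb W}\simeq S_{\mathbb W}\wedge S^{s-V}$. Extend scalars to $E$. ∎

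## 3. $\Gamma$: The construction

### 3.1. The tetrahedron

Let $\theta=2\beta+1$, so that $\theta^2=-7$. Let $\mathbb K=\mathbb Q(\theta)$ and $B=\mathbb K\langle i,j,k\rangle\subset\mathbb D$. Fix an embedding $\mathbb K\subset\mathbb C$. Then $B^\times/\mathbb K^\times$ is a subgroup both of $\mathbb D^\times/\mathbb Q_2^\times$ and of $(B\otimes_{\mathbb K}\mathbb C)^\times/\mathbb C^\times\cong PGL_2(\mathbb C)$.

The reduced norm has signature $(3,1)$ on the real span of $i,j,k,\theta$ in $B\otimes_{\mathbb K}\mathbb C$. We take $\mathcal H$ to be the space of negative lines in this span. Write $\bar x$ for the quaternion conjugate of $x$, and $x^\dagger$ for the complex conjugate of $\bar x$. The action $x\mapsto qxq^\dagger$ identifies $PGL_2(\mathbb C)$ with the orientation-preserving isometries of $\mathcal H$.

The reflection in a positive vector $n$ is $r_n(x)=-n\bar xn/\mathrm{Nrd}(n)$. It follows that $r_nr_m$ is the isometry defined by the quaternion $n\bar m$.

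Consider the vectors
$$n_1=i-j,\qquad n_2=j-k,\qquad n_3=k,\qquad n_4=\tfrac12(\theta-3i-j-k).$$
Their Gram matrix is
$$\begin{pmatrix}2&-1&0&-1\\-1&2&-1&0\\0&-1&1&-\frac12\\-1&0&-\frac12&1\end{pmatrix}.$$
They therefore bound a tetrahedron $T\subset\mathcal H$ with dihedral angles $\pi/m_{ab}$, where
$$m_{12}=m_{34}=3,\qquad m_{23}=m_{14}=4,\qquad m_{13}=m_{24}=2 .$$
Any three of the $n_a$ form a root system of type $B_3$, so $T$ is compact. By Poincaré's theorem (see [Vin]), the reflections $r_a=r_{n_a}$ generate a discrete Coxeter group $W$ with strict fundamental domain $T$. Let $v_a$ be the vertex opposite the $a$-th wall.

Let $\Theta\subset W$ be the rotation subgroup. It is generated by $x_a=r_ar_{a+1}$ for $a=1,2,3$, with relations
$$x_1^3=x_2^4=x_3^3=(x_1x_2)^2=(x_2x_3)^2=(x_1x_2x_3)^4=1.\tag{3.1}$$
These generators are represented by
$$n_1\bar n_2=2\omega,\qquad n_2\bar n_3=-(1+i),\qquad c:=n_3\bar n_4=\tfrac12(-1-i+3j+\theta k).$$
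Their norms are powers of 2, so $\Theta\subset P$. The stabilizer of $v_4$ in $\Theta$ is $\langle x_1,x_2\rangle=\Sigma_4$.

### 3.2. The symmetries

The permutations $(12)(34)$, $(13)(24)$ and $(14)(23)$ preserve the dihedral angles. They therefore define rotations of order two of $T$, and these normalize $\Theta$.

**Lemma 3.2.** *The rotation $(13)(24)$ is defined by $g$, and the rotation $(12)(34)$ by $\tau$. We have*
$$g\omega g^{-1}=c,\qquad \mathrm{Nrd}(g)=-\beta,\qquad \mathrm{Nrd}(\tau)=-2 .$$

*Proof.* An involution in $PGL_2(\mathbb C)$ is represented by a pure quaternion $q$. Conjugation by $q$ fixes the line through $q$ and negates the pure quaternions orthogonal to $q$.

The first rotation exchanges $r_1r_2$ and $r_3r_4$. Comparing norms and traces, we see that it exchanges $\omega$ and $c$. So its axis is spanned by the sum of their pure parts, which is $g$.

The second rotation inverts both $\omega$ and $c$. Its axis is therefore orthogonal to $i+j+k$ and to $-i+3j+\theta k$. The vector $\tau$ has this property. The norms follow from $\beta^2+\beta+2=0$. ∎

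Thus $\nu(g)=3$ and $\nu(\tau)=7$, which gives the following.

$(*)$ *The four symmetries of $T$ permute its vertices simply transitively, and they represent the four cosets of $P$ in $\mathbb D^\times/\mathbb Q_2^\times$.*

Let $\Gamma^1$ now denote the preimage of $\Theta\rtimes\langle\tau\rangle$ in $\mathbb G_2^1$. It is a central extension of that group by $\{\pm1\}$, and it acts properly and cocompactly on $\mathcal H$. We check in Lemma 3.3 that this agrees with the definition in the introduction.

The element $g$ normalizes $\Gamma^1$, and $\zeta(g)$ is a topological generator of $\mathbb Z_2$. Hence
$$\Gamma=\Gamma^1\rtimes\langle g\rangle$$
is an extension of $\mathbb Z$ by $\Gamma^1$. It acts on $\mathcal H$ as above and on $\mathbb R$ by translation through $\mathbb Z$. The resulting action on $\mathcal H\times\mathbb R$ is proper, cocompact and orientation-preserving.

### 3.3. A cell structure with four cells

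Let $e=[v_3,v_4]$ and $e'=ge=[v_1,v_2]$ be the two edges of $T$ with angle $\pi/3$, and let $m$ be the midpoint of $e'$. The triangle $[v_3,v_4,m]$ is preserved by $\tau$ and cuts $T$ into two halves, which $\tau$ exchanges.

The six translates of this triangle under $\langle r_3,r_4\rangle$ form a hexagonal disc transverse to $e'$. Its boundary consists of six translates of $e$.

The 48 translates of the half containing $v_2$, under the stabilizer of $v_2$ in $W$, form a ball which is star-shaped about $v_2$. Its boundary consists of eight hexagons, one for each translate of $e'$ ending at $v_2$.

**Lemma 3.3.** *The $\Gamma^1$-translates of $v_4$, of $e$, of the hexagon and of the ball form a CW structure on $\mathcal H$. The stabilizers of these cells are $G_{48}$, $F_{12}$, $F_{12}'$ and $G_{48}'$. The group $\Gamma^1$ is generated by $G_{48}$ and $\tau$.*

*Proof.* The $W$-translates of $T$ tile $\mathcal H$, so the translates of these cells form a CW structure. Each of the four cells is preserved by a reflection, and $\tau$ exchanges $v_1$ with $v_2$ and $v_3$ with $v_4$. So there is one $\Gamma^1$-orbit in each dimension.

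The stabilizers are those of $v_4$, $e$, $e'=ge$ and $v_2=gv_4$. The stabilizer of $e$ is generated by $\omega$ and $\tau$, since $\tau^2=2=-1$.

Finally, the 1-skeleton is connected, $G_{48}$ is transitive on the edges at $v_4$, and $\tau$ reverses $e$. So $G_{48}$ and $\tau$ generate $\Gamma^1$. ∎

## 4. $\Gamma$: The cohomology

Let $\Pi=\Theta\cap U$. By Lemma 2.1, $\Pi$ is torsion-free and $\Theta=\Pi\rtimes\Sigma_4$. So $N=\mathcal H/\Pi$ is a closed, oriented, aspherical 3-manifold with an action of $\Sigma_4$. In this section, unspecified coefficients are $\mathbb F_2$. We study the restriction map
$$f^*\colon H^*_c(U)\to H^*(\Pi)=H^*(N).$$

### 4.1. The degree

**Proposition 4.1.** *The map $f^*$ is an isomorphism in degree 3.*

*Proof.* Both groups are one-dimensional, so $f^*$ is multiplication by some $d\in\mathbb F_2$. The Hochschild–Serre spectral sequences have edge maps onto their top rows,
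$$\int_U\colon H^*_c(U\rtimes A)\to H^{*-3}(A),\qquad\int_N\colon H^*(\Pi\rtimes A)=H^*_A(N)\to H^{*-3}(A).$$
By naturality, $\int_Nf^*y=d\int_Uy$. It suffices to find a class $y$ with $\int_Nf^*y\neq0$.

We first find the fixed points of $A$ on $N$. Point stabilizers in $\Theta$ inject into $\Sigma_4$, and they are cyclic except at the vertices of the tessellation. There are four $\Theta$-orbits of vertices. Their stabilizers have order 24, so each orbit gives a single point of $N$, which is fixed by $\Sigma_4$. Thus $N^A$ consists of four points.

At each of them, the tangent representation is the sum of the three non-trivial characters of $A$. Its Euler class $w\in H^3(A)$ is non-zero. Let $A_a\subset\Pi\rtimes A$ be the Klein group fixing $v_a$, identified with $A$ by projection. The localization formula in equivariant cohomology (see [AP]) gives
$$w\cdot\int_Nf^*y=\sum_{a=1}^4y|_{A_a}.\tag{4.2}$$

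The groups $A_a$ are the conjugates of $A$ by the four symmetries of $T$. By $(*)$ and Lemma 2.1(2), no two of them are conjugate in $P$. By compactness, there is a finite quotient of $U\rtimes A$ in which they embed and remain pairwise non-conjugate.

In the cohomology of this finite group, let $\mathfrak p_a$ be the kernel of restriction to $A_a$. Quillen proved that $\mathfrak p_a\subset\mathfrak p_b$ only if $A_b$ is conjugate to a subgroup of $A_a$ [Qui, §11]. So for $a=1,2,3$ we may choose a homogeneous class $y_a\in\mathfrak p_a\setminus\mathfrak p_4$.

The product $y=y_1y_2y_3$ restricts to zero on $A_1$, $A_2$ and $A_3$. It is non-zero on $A_4$, because $H^*(A_4)$ is a domain. By (4.2), $\int_Nf^*y\ne0$. ∎

### 4.2. The first cohomology group

**Lemma 4.3.** *$\dim H^1(\Theta,\mathbb F_2)=1$ and $\dim H^1(\Theta,L)=2$.*

*Proof.* We use (3.1). A homomorphism to $\mathbb F_2$ kills $x_1$ and $x_3$, and its value on $x_2$ is arbitrary.

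The map $\Theta\to\Sigma_4$ is injective on finite subgroups. So $x_1$ and $x_3$ act on $L$ with order 3. The elements $x_2$, $x_1x_2$, $x_2x_3$ and $x_1x_2x_3$ act as transpositions.

A crossed homomorphism $z$ on the free group is determined by arbitrary values on the basis $x_2,\ x_1x_2,\ x_2x_3$. A relation $x^n=1$ imposes the condition
$$(1+x+\dots+x^{n-1})z(x)=0 .$$
For the relations with $n=3$ or $n=4$, this operator is zero on $L$. For the two relations with $n=2$, it has rank one.

So the cocycles have dimension $2+1+1=4$. The coboundaries have dimension 2, since $L^\Theta=0$. ∎

### 4.3. The comparison

**Proposition 4.4.** *The map $f^*$ is an isomorphism in all degrees.*

*Proof.* The cochains $C^*_c(U)$ and $C^*(\Pi)$ are algebras in the derived category of $\mathbb F_2[\Sigma_4]$-modules. Cup product followed by projection to $H^3$ makes each of them equivariantly self-dual. The dual of $f^*$ is therefore an equivariant map $f_!\colon C^*(\Pi)\to C^*_c(U)$.

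By Proposition 4.1, $f_!f^*$ is the identity on cohomology. So there is an equivariant splitting
$$C^*(\Pi)\simeq C^*_c(U)\oplus J,$$
where $J$ has cohomology only in degrees 1 and 2. By Poincaré duality, $H^1(J)$ and $H^2(J)$ have the same dimension.

For any $\mathbb F_2[\Sigma_4]$-module $M$, it follows that
$$H^1(\Theta,M)\cong H^1_c(P,M)\oplus\big(H^1(J)\otimes M\big)^{\Sigma_4}.$$
By Lemmas 2.1(3) and 4.3, the last summand vanishes for $M=\mathbb F_2$ and for $M=L$. Both of these modules are self-dual, so $H^1(J)$ has no simple submodule. Hence $H^1(J)=0$, and $J\simeq0$. ∎

**Theorem 4.5.** *Let $H$ be $\mathbb S_2^1$, $\mathbb G_2^1$ or $\mathbb G_2$, let $\Lambda=\Gamma\cap H$, and let $M$ be a finite 2-primary $H$-module.*

1. *The restriction map $H^*_c(H,M)\to H^*(\Lambda,M)$ is an isomorphism.*
2. *$H_*(\Lambda,M[[H]])$ is $M$, concentrated in degree zero.*

*Proof.* (1) Since $U$ is a pro-2 group, $M$ has a filtration by $U$-submodules with quotients $\mathbb F_2$. Proposition 4.4 then gives $H^*_c(U,M)\cong H^*(\Pi,M)$.

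We have $\Gamma^1\cap U=\Pi$, and $\Gamma^1$ surjects onto the finite group $\mathbb G_2^1/U$. Comparing Hochschild–Serre spectral sequences proves the claim for $\mathbb S_2^1$ and $\mathbb G_2^1$.

For $\mathbb G_2$, compare the spectral sequences for the quotients $\mathbb Z\subset\mathbb Z_2$. These two groups have the same cohomology with coefficients in a finite 2-primary $\mathbb Z_2$-module.

(2) The group $\Lambda$ has a classifying space of finite type, so its homology commutes with inverse limits of finite modules. Write $M^\vee$ for the Pontryagin dual of $M$. By (1), the dual of $H_*(\Lambda,M[[H]])$ is
$$H^*(\Lambda,\mathrm{Map}_c(H,M^\vee))\cong H^*_c(H,\mathrm{Map}_c(H,M^\vee)).$$
This is $M^\vee$, concentrated in degree zero. ∎

## 5. $L_{K(2)}S^0$: The fixed points and the resolution

*Proof of Theorem 1.1.* The actions were constructed in Section 3.2, and the cohomological statement is Theorem 4.5(1).

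Let $H$ be $\mathbb G_2$ or $\mathbb G_2^1$, and let $\Lambda=\Gamma\cap H$. Consider the natural map
$$E^{hH}\wedge X\to(E\wedge X)^{h\Lambda}.$$
It is the totalization of a map from the Amitsur complex of $E^{hH}\to E$, smashed with $X$, to $\mathrm{Map}(\Lambda^\bullet,E\wedge X)$. For $X$ finite of type 2, the induced map of $E_2$-terms is the isomorphism of Theorem 4.5(1). So the map is an equivalence for such $X$.

The target is a finite limit of homotopy fixed point spectra for finite groups, as in (2.3). By the norm equivalence, it preserves $K(2)$-local colimits in $X$. The source does too. Since a finite complex of type 2 generates the $K(2)$-local category, the map is an equivalence for all $X$. ∎

**Corollary 5.1.** *The functor $X\mapsto E\wedge X$ is a fully faithful embedding of the $K(2)$-local category into $K(2)$-local $\Gamma$-equivariant $E$-modules.*

*Proof.* Its right adjoint is $(-)^{h\Gamma}$, and we have just shown that the unit is an equivalence. ∎

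*Proof of Theorem 1.2.* Take the barycentric subdivision of a $\Gamma$-invariant triangulation of $\mathcal H\times\mathbb R$. Its simplices modulo $\Gamma$ form a category with finite nerve, and $E^{h\Gamma}$ is the limit of the rings $E^{h\Gamma_\sigma}$ over this category. This proves the first statement.

For the second, we use the tessellation by tetrahedra. Modulo $\Theta$, it has four vertices, six edges, four faces, and the two tetrahedra $T$ and $r_1T$. The rotation $\tau$ acts on the walls by $(12)(34)$. So the orbits under $\Gamma^1$ are as follows.

| Cells | Orbits | Stabilizers in $\Gamma^1$ |
|---|---|---|
| vertices | 2 | $G_{48}$, $G_{48}'$ |
| edges with angle $\pi/3$ | 2 | $F_{12}$, $F_{12}'$ |
| edges with angle $\pi/4$ | 1 | $\langle1+i\rangle$ |
| edges with angle $\pi/2$ | 1 | $\langle-1,i+j\rangle$ |
| faces | 2 | $\langle-1\rangle$, $\langle-1\rangle$ |
| tetrahedra | 2 | $\langle\tau\rangle$, $\langle\omega\tau\rangle$ |

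Here we used $n_1\bar n_3=i+j$ and $r_1\tau r_1=r_1r_2\tau$. Note that $\omega\tau=\omega^{-1}\tau\omega$ is conjugate to $\tau$.

The element $\tau$ is odd, and in every row the even part of the stabilizer fixes the cell pointwise. By Lemma 2.4, the layer (2.3) in dimension $s$ is $\Sigma^{-s}A^s$.

Now give $\mathbb R$ the cell structure with vertices at the integers, and give $\mathcal H\times\mathbb R$ the product structure. The $\Gamma$-orbits of its $s$-cells correspond to the $\Gamma^1$-orbits of cells of $\mathcal H$ of dimension $s$ or $s-1$, with the same stabilizers. The resulting tower is the stated resolution. ∎

## 6. $E^{h\mathbb G_2^1}$: The duality resolution

We now use the cell structure of Lemma 3.3.

### 6.1. The algebraic resolution

*Proof of Theorem 1.3(a).* Let $\Lambda=\Gamma\cap\mathbb S_2^1$. Each stabilizer in Lemma 3.3 contains an odd element, so $\Lambda$ also has one orbit of cells in each dimension. Its stabilizers are $G_{24}$, $C_6$, $C_6'$ and $G_{24}'$, and they preserve the orientations of the cells. So the complex
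$$\mathbb Z_2[[\mathbb S_2^1]]\otimes_{\mathbb Z[\Lambda]}C_*(\mathcal H)$$
has the stated terms.

The module $\mathbb Z_2[[\mathbb S_2^1]]$ has no higher homology for finite subgroups. This complex therefore computes $H_*(\Lambda,\mathbb Z_2[[\mathbb S_2^1]])$. By Theorem 4.5(2) and passage to the limit, the homology is $\mathbb Z_2$ in degree zero. It remains to compute the boundaries.

Let $e_0=v_4$, and let $e_1$ be $e$ oriented from $v_3$ to $v_4$. Direct multiplication gives
$$\tau(i-j)=2(1-\beta\omega)=2t,\qquad\mathrm{Nrd}(t)=-1 .$$
So $t\in\Lambda$. Since $i-j\in G_{48}$ fixes $v_4$, we have $tv_4=\tau v_4=v_3$. Hence $\partial e_1=(1-[t])e_0$.

The boundary of the hexagon $e_2$ is the alternating sum of the translates of $e_1$ under $\langle r_3,r_4\rangle$. That is,
$$\partial e_2=(1+[c]+[c]^2)(e_1-r_3e_1).$$
Now $r_1$ fixes $e_1$ and $\tau$ reverses it, so $-r_3e_1=r_3r_1\tau e_1$. The isometry $r_3r_1\tau$ is defined by
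$$\tfrac12n_3\bar n_1\tau=-\tfrac12k(i-j)\tau=-k\bar t=kt^{-1}.$$
This gives the second formula.

Finally, let $q$ run over $1,i,j,k$. The edges of the 1-skeleton at $v_4$ are the four edges $qe_1$, which point towards $v_4$, and the four edges $qt^{-1}e_1$, which point away from it. The hexagon is transverse to $ge_1$, and the ball $e_3$ is centered at $gv_4$. Its eight faces are transverse to the $g$-translates of these eight edges, with the corresponding signs. This gives the third formula, for one of the two orientations of $e_3$. ∎

### 6.2. Self-duality

Let $S^{\mathcal T}$ be the sphere with $\Gamma$-action given by the tangent bundle of the contractible manifold $\mathcal H\times\mathbb R$. The next lemma is an instance of the linearization theorem of [BGHS] and [Cla]. In the form we need, it follows from Theorem 1.1.

**Lemma 6.1.** *There is a $\Gamma$-equivariant equivalence $DE\simeq E\wedge S^{-\mathcal T}$.*

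*Proof.* The group $\Gamma\times\Gamma$ acts on $\mathrm{Map}(E,E)$, the first factor through the target. By Theorem 1.1 and (2.2),
$$DE\simeq\mathrm{Map}(E,E)^{h(\Gamma\times1)}\simeq(\mathrm{Map}(E,E)\wedge S^{-\mathcal T})_{h(\Gamma\times1)} .$$
Multiplication $E\to\mathrm{Map}(E,E)$ is equivariant for the diagonal subgroup. It therefore gives an equivariant map from $E\wedge S^{-\mathcal T}$ to the right-hand side.

Smash this map with a finite complex $X$ of type 2. We have $\pi_t\mathrm{Map}(E,E\wedge X)\cong(E_tX)[[\mathbb G_2]]$ by [Str]. By Theorem 4.5(2), the homotopy orbit spectral sequence is concentrated on the zero line, and our map is an isomorphism onto that line. ∎

*Proof of Theorem 1.3(b) and (c).* Lemma 2.4 applies to the vertex, the edge and the hexagon. This identifies the first three layers of the tower for $E^{h\Gamma^1}$.

The ball contributes $(E\wedge S^{-\rho})^{hG_{48}'}$, where $\rho$ is the three-dimensional rotation representation. By Lemma 6.1 and the norm equivalence, this layer is $\Sigma DE^{hG_{48}'}$. It is known that $DE^{hG_{48}}\simeq\Sigma^{44}E^{hG_{48}}$ as $E^{hG_{48}}$-modules [Bob, BGHS]. So
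$$(E\wedge S^{-\rho})^{hG_{48}'}\simeq\Sigma^{45}E^{hG_{48}'},\tag{6.2}$$
which proves (b).

For (c), let $\mathcal G=\Gamma^1e$ be the 1-skeleton, and let $\mathcal G'=g\mathcal G=\Gamma^1e'$. Then $Q=\mathrm{Map}(\mathcal G_+,E)^{h\Gamma^1}$. The element $g$ identifies $Q$ with $Q'=\mathrm{Map}(\mathcal G'_+,E)^{h\Gamma^1}$.

Each tetrahedron is the join of an edge of $\mathcal G$ with an edge of $\mathcal G'$. So $\mathcal H$ is the union of invariant regular neighborhoods of these two graphs, which meet along their common boundary. Let $N'$ be the neighborhood of $\mathcal G'$. By (2.2) and Lemma 6.1, the fiber of $E^{h\Gamma^1}\to Q$ is
$$\mathrm{Map}(N'/\partial N',E)^{h\Gamma^1}\simeq\Sigma(\mathcal G'_+\wedge E\wedge S^{-\mathcal T})_{h\Gamma^1}\simeq\Sigma(\mathcal G'_+\wedge DE)_{h\Gamma^1}.$$

There is a natural map $(\mathcal G'_+\wedge DE)_{h\Gamma^1}\to DQ'$. On each orbit of cells it has the form $(DE)_{hF}\to D(E^{hF})$ with $F$ finite, which is an equivalence by the norm equivalence. So the fiber is $\Sigma DQ'\simeq\Sigma DQ$. ∎

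## 7. $L_{K(2)}X$: A family of differentials

The inclusion $S^0\to S^\rho$ induces a map of $E^{hG_{48}}$-modules
$$a_\rho\colon(E\wedge S^{-\rho})^{hG_{48}}\to E^{hG_{48}} .$$
By (6.2), this map is multiplication by an element of $\pi_{45}E^{hG_{48}}\cong\mathbb Z/2$.

We use the following facts about the homotopy fixed point spectral sequence for $E^{hG_{24}}$ [Bau, BG]. The discriminant $\Delta$ is a unit and a $d_3$-cycle. Up to a unit, $\bar\kappa$ is detected by $\Delta c_2$, where $c_2$ generates $H^4(G_{24},\mathbb Z)$. The product $\eta\bar\kappa$ is non-zero and is detected in filtration 5. In particular, $\eta c_2\ne0$ on the $E_4$-page.

**Lemma 7.1.** *The map $a_\rho$ is multiplication by $\eta_1\bar\kappa$.*

*Proof.* It suffices to show that $a_\rho\neq0$. Suppose that $a_\rho=0$, and let $S(\rho)$ be the unit sphere of $\rho$. By Galois descent, $E\to\mathrm{Map}(S(\rho)_+,E)$ then has an equivariant retraction. So the map from the spectral sequence for $E^{hG_{24}}$ to the spectral sequence
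$$H^s_{G_{24}}(S(\rho),E_t)\Longrightarrow\pi_{t-s}\mathrm{Map}(S(\rho)_+,E)^{hG_{24}}$$
is injective on every page.

The sphere $S(\rho)$ is the projective line of the standard representation of $G_{24}\subset SU(2)$. We may take $c_2$ to be the second Chern class of this representation. Over $S(\rho)$, the representation splits as a line bundle plus its inverse. If $x\in H^2_{G_{24}}(S(\rho),\mathbb Z)$ is the Chern class of the line bundle, then $c_2=-x^2$.

The class $x$ is pulled back from $\mathbb CP^\infty$, whose 4-cell is attached by $\eta$. Hence
$$d_3(x)=\eta x^2=\eta c_2 .$$
This contradicts injectivity on the $E_4$-page. ∎

*Proof of Theorem 1.4.* Choose $z\in\pi_m(E^{hG_{48}'}\wedge X)$ with $\eta_1\bar\kappa z\ne0$. Let $y$ be its image under the inclusion of the last layer,
$$\Sigma^{45}E^{hG_{48}'}\wedge X\to E^{h\Gamma^1}\wedge X .$$
We evaluate $y$ at two points of $\mathcal H$.

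The vertex $v_4$ lies in the 2-skeleton, so $y$ restricts to zero in $E^{hG_{48}}\wedge X$. The point $gv_4$ is the center of the ball, so $y$ restricts to $a_\rho z$ in $E^{hG_{48}'}\wedge X$. By Lemma 7.1, this is $\eta_1\bar\kappa z\ne0$.

The class $gy$ restricts to zero in $E^{hG_{48}'}\wedge X$, because $y$ restricts to zero in $E^{hG_{48}}\wedge X$. Hence $gy\neq y$. Classes in the image of $\pi_*L_{K(2)}X$ are fixed by $g$, so $y$ does not lift.

Finally, $\eta_1\bar\kappa$ is not divisible by 2, so it is non-zero in $\pi_{45}(E^{hG_{48}}\wedge V(0))$. Taking $z$ to be the image of a power of the unit $\Delta^8$ gives the last statement. ∎
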